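\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\uin}{u^{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Euler equations with rough transport noise]{Non-uniqueness and Onsager's threshold for the Euler equations with spatially rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Euler equations on $\T^d$, $d\ge2$, with a Stratonovich transport noise of spatial regularity $\alpha\in(1/2,1)$, such as Kraichnan noise. For every $\gamma<\min\{1/3,2\alpha-1\}$ we construct non-unique global, probabilistically strong $C^\gamma$ solutions. One may prescribe either their energy, up to a large stopping time, or their H\"older initial datum. For $\alpha\ge2/3$ we show that the threshold for energy conservation is exactly $1/3$.
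\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the incompressible Euler equations with transport noise on the torus $\T^d$, $d\ge2$,
\begin{equation}\label{euler}
du+\cP\dv(u\otimes u)\,dt=\sum_{k\ge1}\cP(b_k\cdot\nabla u)\circ dW^k,\qquad \dv u=0.
\end{equation}
The unknown $u$ is the velocity, $\cP$ is the Leray projection, the $W^k$ are independent Brownian motions, and the integral is of Stratonovich type. The advecting field $\sum_kb_kW^k$ has only $\alpha\in(1/2,1)$ derivatives in space, as in Kraichnan's model of turbulence \cite{Kr}. We prove that such a noise does not restore uniqueness in $C^\gamma$ for $\gamma<\min\{1/3,2\alpha-1\}$, and that Onsager's conjecture holds for \eqref{euler} when $\alpha\ge2/3$.

For the deterministic equations, Onsager \cite{On} predicted that $C^\gamma$ solutions conserve energy when $\gamma>1/3$ and may dissipate it when $\gamma<1/3$. Conservation was proved by Constantin, E and Titi \cite{CET}. The program of De Lellis and Sz\'ekelyhidi \cite{DS} led to Isett's proof of the second half \cite{Is}, and to solutions with prescribed energy \cite{BDSV}. The planar case is due to Giri and Radu \cite{GR} and, with prescribed energy, to Du, Li and Ye \cite{DLY}.

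L\"u, L\"u and Zhu \cite{LLZ} proved Onsager's conjecture in three dimensions for additive noise; see \cite{CZ,LZ} for recent work on stochastic Euler equations. The closest result to ours is that of Hofmanov\'a, Lange and Pappalettera \cite{HLP}. For finitely many smooth $b_k$ in three dimensions, they construct solutions of \eqref{euler} with a small H\"older exponent and prescribed energy up to a stopping time. They leave open the global existence of probabilistically strong solutions for given data. Their proof, like that of \cite{Pa} for the Navier--Stokes equations, removes the noise by composing with its flow of diffeomorphisms. Rough noise need not have such a flow \cite{LR}, and it is known to regularize: it smooths passive scalars \cite{GGM}, and it gives uniqueness for the planar vorticity equation with unbounded vorticity \cite{CM}. Suitable transport noise also prevents blow-up for the Navier--Stokes equations with high probability \cite{Ag}. It is therefore natural to ask whether H\"older solutions of \eqref{euler} remain flexible when the noise is rough.

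We know of no earlier construction of dissipative H\"older solutions for a transport noise that is not Lipschitz in space. Our result reaches every exponent below $1/3$ for the Kraichnan noise of regularity $2/3$, which is the value associated with the Kolmogorov spectrum (see \cite{AV}). It also solves, for our class of noises, the Cauchy problem raised in \cite{HLP}. The restriction $\gamma<2\alpha-1$ has a simple meaning. At frequency $\lambda$, a $C^\gamma$ flow turns over in time $\lambda^{\gamma-1}$, while the noise deforms it in time $\lambda^{2\alpha-2}$, and we need the first time to be the shorter. The same comparison appears for fractional dissipation \cite{DR}.

The main difficulty is that the noise sweeps each wave over many wavelengths during its lifetime, so it is not a perturbation, while the nonlocal operator $\cP$ prevents it from being a pure transport. Our starting point is the observation of Lin, Liu and Wang \cite{LLW}, made for the stochastic Boussinesq system, that $\cP(b\cdot\nabla u)-b\cdot\nabla u$ is of order zero in $L^p$ when $u$ is divergence free. We apply it to each noise mode, to stress tensors, and to the It\^o correction. It shows that, for a tensor carried by the joint flow of the velocity and the truncated noise, every remaining noise term is small. We leave these terms in the equation as a \emph{martingale error} and cancel them at the next stage, together with the Reynolds stress.

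The deterministic part of the scheme borrows from \cite{GR} the linearized corrector, the separation of waves in time, and the time scale. We replace their repeated Newton steps by a feedback rule, which is automatically adapted: the defect observed at the start of a time window is cancelled during that window. As in \cite{DLY}, the energy correction is coupled to the corrector. The insertion of initial data and the continuation past stopping times follow the strategy of \cite{LLZ}.

Section \ref{s2} fixes notation and states the results. Section \ref{s3} contains the linear $L^p$ estimates. In Section \ref{s4} we construct solutions up to a stopping time, and in Section \ref{s5} we extend them to all times. Section \ref{s6} proves energy conservation.

\section{Notations and preliminaries}\label{s2}
\subsection{Functional settings}
We give $\T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized measure, and write $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ for the $L^p$ norm and the $L^2$ product. A field is \emph{solenoidal} if it has zero divergence and zero mean. Our conventions are $(\nabla v)_{il}=\partial_lv_i$, $(\dv Z)_i=\partial_lZ_{il}$ and $\partial_h=h\cdot\nabla$. For solenoidal $v$ put
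\[
\cR v=\Delta^{-1}(\nabla v+\nabla v^T),\qquad \mathcal Av=\Delta^{-1}(\nabla v-\nabla v^T),\qquad \|v\|_*=\|\cR v\|_p,
\]
where $p\in(d,\infty)$ is fixed later. Then $\dv\cR v=\dv\mathcal Av=v$ and $\|\cP\dv Z\|_*\lesssim\|Z\|_p$. Since $\mathcal Av$ is antisymmetric,
\begin{equation}\label{pot}
\partial_vh=\dv(\nabla h\,\mathcal Av).
\end{equation}

Given a frequency $\mu\ge1$, let $\|f\|_{n,p}=\sum_{i\le n}\mu^{-i}\|\nabla^if\|_p$. Rescaling by $\mu$ shows that, uniformly in $\mu$,
\begin{equation}\label{sob}
\|fg\|_{n,p}\lesssim\|f\|_{n,\infty}\|g\|_{n,p},\qquad \|f\|_{n,\infty}\lesssim\mu^{d/p}\|f\|_{n+1,p}.
\end{equation}
Likewise, if $X$ is a volume-preserving diffeomorphism with $\|\nabla X-I\|_{n,\infty}\le1/2$, then composition with $X$ or $X^{-1}$ is uniformly bounded for $\|\cdot\|_{n,p}$ and $\|\cdot\|_{n,\infty}$. For a sequence we write $\|(f_k)\|=(\sum_k\|f_k\|^2)^{1/2}$ in any norm. Finally, $\Pi_\nu$ is a smooth radial Fourier cutoff, equal to one for $|\xi|\le\nu/2$ and to zero for $|\xi|\ge\nu$.

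\subsection{Stochastic preliminaries}
The $W^k$ are Brownian motions for a filtration $(\mathcal F_t)$ satisfying the usual conditions. An \emph{It\^o field} is an adapted process, smooth in $x$, with $df=f_0\,dt+\sum_kf_k\,dW^k$. Here the sum is finite, and the coefficients are progressive and have spatial derivatives locally bounded in time.

We use the following facts from \cite[Chapters 3 and 4]{Ku}. Let $u$ be a bounded progressive divergence-free trigonometric polynomial of bounded degree. For a finite set of indices $k$, the equation
\begin{equation}\label{flow}
dX=u(t,X)\,dt-\sum_kb_k(X)\circ dW^k
\end{equation}
generates a flow of smooth volume-preserving diffeomorphisms. The flow and its inverse are It\^o fields, and compositions with them obey the It\^o--Wentzell formula.

\subsection{Assumptions on the noise}
\begin{assumption}\label{ass}
Each $b_k$ is a real divergence-free trigonometric polynomial with spectrum in $\{\nu_k\le|\xi|\le2\nu_k\}$, where $1\le\nu_k\to\infty$. For some $\alpha\in(1/2,1)$, the numbers $\theta_k=\|b_k\|_\infty$ satisfy
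\[
\sum_k\theta_k^2\nu_k^{2\alpha}<\infty .
\]
\end{assumption}
We assume no smallness, isotropy or nondegeneracy. The \emph{Kraichnan noise of regularity} $\alpha_0\in(1/2,1)$ consists of a constant multiple of the fields $|\xi|^{-d/2-\alpha_0}v\cos(\xi\cdot x)$ and $|\xi|^{-d/2-\alpha_0}v\sin(\xi\cdot x)$. Here $\xi\in\mathbb Z^d\setminus\{0\}$, and $v$ runs over an orthonormal basis of $\xi^\perp$. It satisfies Assumption \ref{ass} for every $\alpha\in(1/2,\alpha_0)$.

Bernstein's inequalities give $\|\nabla^nb_k\|_\infty\lesssim\theta_k\nu_k^n$ and $\|\mathcal Ab_k\|_\infty\lesssim\theta_k/\nu_k$. Moreover,
\begin{equation}\label{sums}
\sum_{\nu_k\le\lambda}\theta_k^2\nu_k^2\lesssim\lambda^{2-2\alpha},\qquad \sum_{\nu_k>\lambda}\theta_k^2\lesssim\lambda^{-2\alpha}.
\end{equation}

\subsection{Definitions of solutions and main results}
The operator $L_k=\cP\partial_{b_k}$ is antisymmetric on solenoidal fields. For smooth $f$ we have $\|L_kf\|_2\lesssim\theta_k$ and $\|L_k^2f\|_2\lesssim\theta_k^2\nu_k$, so the series below converge.

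\begin{definition}
A solution of \eqref{euler} is an adapted solenoidal process with continuous paths in $L^2$ such that, for every smooth solenoidal $f$,
\[
d\langle u,f\rangle=\Big(\langle u\otimes u,\nabla f\rangle+\frac12\sum_k\langle u,L_k^2f\rangle\Big)dt-\sum_k\langle u,L_kf\rangle\,dW^k .
\]
It is probabilistically strong if it is adapted to the augmented filtration of $(W^k)$.
\end{definition}

\begin{theorem}\label{main}
Let $d\ge2$, let Assumption \ref{ass} hold, and set $\gamma_*=\min\{1/3,2\alpha-1\}$.
\begin{enumerate}[\rm(i)]
\item Let $0<\gamma<\gamma_*$, $T>0$, $M\ge3$ and $e_0\in[1/M,M]$. There is a deterministic $\uin\in C^\gamma$ with the following property. For every $M$-Lipschitz function $e:[0,T]\to[1/M,M]$ with $e(0)=e_0$, there are a probabilistically strong solution $u\in C([0,\infty);C^\gamma)$ with $u(0)=\uin$ and a stopping time $\sigma\in(0,T]$ such that
\[
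\|u(t)\|_2^2=e(t)\quad\text{for }t\le\sigma,\qquad \PP(\sigma=T)\ge1-1/M .
\]
\item Let $0<\gamma<\gamma_*$ and $\gamma<\gamma'<1$. Every solenoidal $\uin\in C^{\gamma'}$ is the initial datum of infinitely many probabilistically strong solutions $u\in C([0,\infty);C^\gamma)$ with distinct laws.
\item Let $\gamma>\max\{1/3,1-\alpha\}$. If a solution belongs to $L^3(0,T;C^\gamma)$ almost surely, then $\|u(t)\|_2$ is almost surely constant on $[0,T]$.
\end{enumerate}
\end{theorem}

Taking $e$ strictly decreasing gives the following form of Onsager's conjecture.

\begin{corollary}
Suppose $\alpha\ge2/3$, or that the noise is Kraichnan of regularity $\alpha_0\ge2/3$. Then solutions in $C_tC_x^\gamma$ conserve energy if $\gamma>1/3$. If $\gamma<1/3$, there are such solutions whose energy strictly decreases on any given interval $[0,T]$, with probability as close to one as we wish.
\end{corollary}

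As in \cite{HLP,LLZ}, the energy in (i) is prescribed only up to a stopping time. For $\alpha<2/3$ the exponents in (i) and (iii) do not meet, and we do not claim that they are optimal.

\section{$L^p$ estimates for the linear equation}\label{s3}
Let $\mathfrak T$ be the algebra of multipliers generated by constant matrices and the operators $\partial_i\partial_l\Delta^{-1}$. An operator is \emph{of type $h$} if it is a finite sum of terms $\mathcal T(\partial_lh_m)\mathcal T'$, with $\mathcal T,\mathcal T'\in\mathfrak T$ independent of $h$. By the Calder\'on--Zygmund theorem and \eqref{sob}, its norm for $\|\cdot\|_{n,p}$ is $\lesssim\|\nabla h\|_{n,\infty}$ whenever $1<p<\infty$. Part (a) below is the observation of \cite{LLW}.

\begin{lemma}\label{key}
Let $h$ be smooth and divergence free.
\begin{enumerate}[\rm(a)]
\item On divergence-free fields, $\cP\partial_h=\partial_h-\mathcal Q_h$ with $\mathcal Q_h$ of type $h$.
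\item There are operators $\cC_h,\cK_h$ of type $h$ such that, for every matrix field $Z$ and $v=\cP\dv Z$,
\[
\cP\partial_hv=\cP\dv(\partial_h+\cC_h)Z,\qquad \cP\dv(h\otimes v+v\otimes h)=\cP\dv(\partial_h+\cK_h)Z .
\]
\item If $\cC$ is of type $h$, then $[\partial_h,\cC]$ has norm $\lesssim\|\nabla h\|_\infty^2+\|h\|_\infty\|\nabla^2h\|_\infty$ on $L^p$, $1<p<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\dv v=0$, then $\dv\partial_hv=\dv\partial_vh$. This gives (a) with $\mathcal Q_hv=\nabla\Delta^{-1}\dv(\partial_vh)$.

For (b), write $v=\dv(Z-\pi I)$ with $\pi=\Delta^{-1}\partial_i\partial_lZ_{il}$. Every matrix field $Y$ satisfies $\partial_h\dv Y=\dv(\partial_hY-Y\nabla h^T)$, and $\cP\dv((\partial_h\pi)I)=0$. So we may take $\cC_hZ=-(Z-\pi I)\nabla h^T$. By \eqref{pot}, we may then take $\cK_hZ=\cC_hZ+\nabla h\,\mathcal A\cP\dv Z$.

For (c), the condition $\dv h=0$ gives
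\begin{gather*}
[\partial_h,\partial_i]f=-\partial_ih_l\,\partial_lf=-\partial_l(f\,\partial_ih_l),\\
[\partial_h,\Delta^{-1}]f=\Delta^{-1}\partial_m\big((\partial_mh_l+\partial_lh_m)\partial_l\Delta^{-1}f\big).
\end{gather*}
By the Leibniz rule, $[\partial_h,\partial_i\Delta^{-1}\partial_l]$ is of type $h$, and hence so is $[\partial_h,\mathcal T]$ for every $\mathcal T\in\mathfrak T$. Thus $[\partial_h,\cC]$ is a sum of products of two operators of type $h$ and of terms $\mathcal T(\partial_h\partial_lh_m)\mathcal T'$.
\end{proof}

Fix a cutoff $\lambda\ge1$. In the rest of this section, sums run over $\nu_k\le\lambda$, and It\^o fields are driven by these $W^k$. For a solenoidal It\^o field $v$, we write $\cS v=F\,dt+\sum G_k\,dW^k$ to mean
\begin{equation}\label{S}
dv=\Big(F+\sum\big(\tfrac12L_k^2v+L_kG_k\big)\Big)dt+\sum(L_kv+G_k)\,dW^k .
\end{equation}
This determines $F$ and $G_k$ linearly in terms of $v$, and $\cS v=0$ is the linear Stratonovich equation. By antisymmetry of $L_k$,
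\begin{equation}\label{ito}
d\|v\|_2^2=\big(2\langle v,F\rangle+\|(G_k)\|_2^2\big)dt+2\sum\langle v,G_k\rangle\,dW^k .
\end{equation}
Given $u$ as in \eqref{flow} and an It\^o field $Z$, we similarly write $\cD Z=A_0\,dt+\sum A_k\,dW^k$ to mean
\begin{equation}\label{D}
dZ=\Big(A_0-\partial_uZ+\sum\big(\tfrac12\partial_{b_k}^2Z+\partial_{b_k}A_k\big)\Big)dt+\sum(\partial_{b_k}Z+A_k)\,dW^k .
\end{equation}
By the It\^o--Wentzell formula, \eqref{D} is equivalent to
\[
d[Z(X)]=A_0(X)\,dt+\sum A_k(X)\,dW^k
\]
for the flow \eqref{flow}, started at any earlier time.

\begin{lemma}\label{lin}
Let $\cD Z=A_0\,dt+\sum A_k\,dW^k$, $v=\cP\dv Z$ and $\cC_k=\cC_{b_k}$. Then
\begin{multline*}
\cS v+\cP\dv(u\otimes v+v\otimes u)\,dt\\
=\cP\dv\Big((A_0+\cK_uZ+\mathcal E)\,dt+\sum(A_k-\cC_kZ)\,dW^k\Big),
\end{multline*}
where
\[
\|\mathcal E\|_p\lesssim\lambda^{2-2\alpha}\|Z\|_p+\lambda^{1-\alpha}\|(A_k)\|_p,\qquad \|(\cC_kZ)\|_p\lesssim\lambda^{1-\alpha}\|Z\|_p .
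\]
\end{lemma}
\begin{proof}
Apply $\cP\dv$ to \eqref{D} and compare with \eqref{S}, using $L_k\cP\dv=\cP\dv(\partial_{b_k}+\cC_k)$. We find $G_k=\cP\dv(A_k-\cC_kZ)$ and $F=\cP\dv(A_0-\partial_uZ+\mathcal E)$, with
\begin{align*}
\mathcal E&=\sum\Big(\tfrac12\partial_{b_k}^2Z+\partial_{b_k}A_k-\tfrac12(\partial_{b_k}+\cC_k)^2Z-(\partial_{b_k}+\cC_k)(A_k-\cC_kZ)\Big)\\
&=\sum\Big(\tfrac12[\partial_{b_k},\cC_k]Z+\tfrac12\cC_k^2Z-\cC_kA_k\Big).
\end{align*}
Lemma \ref{key}(b) gives the identity. Lemma \ref{key}(c) and \eqref{sums} give the bounds.
\end{proof}

\section{Local existence}\label{s4}
\begin{theorem}\label{local}
Let $0<\gamma<\gamma_*$, $T>0$ and $M\ge3$. Suppose we are given one of the following:
\begin{enumerate}
\item[\rm(E)] an $M$-Lipschitz function $e:[0,T]\to[1/M,M]$;
\item[\rm(C)] an $\mathcal F_0$-measurable solenoidal $\uin$ with $\|\uin\|_{C^{\gamma'}}\le M$, where $\gamma<\gamma'<1$.
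\end{enumerate}
Then there are a stopping time $\sigma\in(0,T]$ with $\PP(\sigma=T)\ge1-1/M$ and a solution $u$ on $[0,\sigma]$, bounded in $C([0,\sigma];C^\gamma)$ by a deterministic constant.

In case {\rm(E)}, $\|u(t)\|_2^2=e(t)$, and $u(0)$ is deterministic and depends on $e$ only through $e(0)$. In case {\rm(C)}, $u(0)=\uin$, and for any given $K$ we can arrange that $\sup_{t\le T}\|u(t)\|_2\ge K$ on $\{\sigma=T\}$.
\end{theorem}

\subsection{Truncated system}
Fix $\beta\in(\gamma,\gamma_*)$, with $\beta<\gamma'$ in case (C), and put $s=\min\{\beta,\frac12(\frac13-\beta)\}$. Choose $r\in(1,3/2)$ so close to one that
\begin{equation}\label{r}
r(\beta+s)<\tfrac13,\qquad r\beta+10(r-1)<2\alpha-1,\qquad r^2(1+\beta)<1+\gamma',
\end{equation}
the last condition applying in case (C) only. We then choose, in this order, a small $\epsilon>0$, the exponent $p=2d/\epsilon$, a large integer $N$, and a large integer $\lambda_0$. Let $\delta_1=1$ in case (E) and $\delta_1=\lambda_0^2$ in case (C), and set
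\begin{gather*}
\lambda_{q+1}=\lceil\lambda_q^r\rceil,\qquad \mu_q=\lambda_q^{1+\epsilon},\qquad \Lambda_q=\lambda_{q+1}/\lambda_q,\\
\delta_q=\delta_1(\lambda_1/\lambda_q)^{2\beta},\qquad \tau_q=\delta_{q+1}^{-1/2}\lambda_q^{-1}\Lambda_q^{-1/3}.
\end{gather*}
Implicit constants never depend on $q$, $\lambda_0$ or $\omega$.

An \emph{approximate solution of level $q$} consists of a stopping time $\sigma_q\in(0,T]$ and a solenoidal It\^o field $u_q$ on $[0,\sigma_q]$ with the following properties. The field is a trigonometric polynomial of degree at most $\mu_q$, driven by the $W^k$ with $\nu_k\le\lambda_q$. With the cutoff $\lambda_q$ in $\cS$, define its errors by
\begin{equation}\label{approx}
\cS u_q+\cP\dv(u_q\otimes u_q)\,dt=F_q\,dt+\sum_{\nu_k\le\lambda_q}G_{q,k}\,dW^k .
\end{equation}
We require that
\begin{equation}\label{ind}
\begin{gathered}
\|\nabla u_q\|_p\le\delta_q^{1/2}\mu_q,\qquad \|F_q\|_*\le\delta_{q+1}\Lambda_q^{-2s},\\
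\|(G_{q,k})\|_*\le\delta_{q+1}\tau_q^{1/2}\Lambda_q^{-1},
\end{gathered}
\end{equation}
and that
\begin{equation}\label{ind2}
\begin{cases}
\delta_{q+1}/M\le e-\|u_q\|_2^2\le M\delta_{q+1}&\text{in case (E)},\\
u_q(0)=\Pi_{\lambda_q^{1/r}}\uin&\text{in case (C)}.
\end{cases}
\end{equation}
By \eqref{S}, the errors are trigonometric polynomials of degree at most $5\mu_q$.

\begin{lemma}\label{step}
Given an approximate solution of level $q$, there is one of level $q+1$ with
\[
\sigma_{q+1}\le\sigma_q,\qquad \PP(\sigma_{q+1}<\sigma_q)\le\lambda_q^{-1},\qquad \|u_{q+1}-u_q\|_p\lesssim\delta_{q+1}^{1/2}.
\]
In case {\rm(E)}, $u_{q+1}(0)$ is a deterministic function of $u_q(0)$ and $e(0)$. In case {\rm(C)},
\[
\sup_{t\le\tau_q}\|u_{q+1}-u_q\|_2\gtrsim\delta_{q+1}^{1/2}\Lambda_q^{-s/2}\quad\text{on }\{\sigma_{q+1}\ge\tau_q\}.
\]
\end{lemma}
The proof is given in Section \ref{s43}. We first deduce the theorem from it.

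\subsection{Proof of Theorem \ref{local}}
Take $\sigma_0=T$. In case (E) start from $u_0=0$. In case (C) start from the time-independent field $u_0=\Pi_{\lambda_0^{1/r}}\uin$. Its errors are $G_{0,k}=-L_ku_0$ and $F_0=\cP\dv(u_0\otimes u_0)+\frac12\sum L_k^2u_0$. Hence $\|(G_{0,k})\|_*\lesssim1$ and $\|F_0\|_*+\|\nabla u_0\|_p\lesssim\lambda_0$. Since $\delta_1=\lambda_0^2$ and $\delta_1\tau_0^{1/2}\Lambda_0^{-1}=\lambda_0\Lambda_0^{-7/6}$, the bounds \eqref{ind} hold for large $\lambda_0$.

Iterate Lemma \ref{step} and let $\sigma=\inf_q\sigma_q$. Then $\PP(\sigma<T)\le\sum\lambda_q^{-1}\le1/M$. By the Borel--Cantelli lemma the sequence $\sigma_q$ is eventually constant, so $\sigma>0$ almost surely. Bernstein's inequality gives
\[
\|u_{q+1}-u_q\|_{C^\gamma}\lesssim\delta_{q+1}^{1/2}\mu_{q+1}^{\gamma+d/p}.
\]
This is summable for small $\epsilon$. Thus $u_q\to u$ in $C([0,\sigma];C^\gamma)$, uniformly in $\omega$.

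Test \eqref{approx}, written in the form \eqref{S}, against a smooth solenoidal $f$. The terms $\langle F_q,f\rangle$ and $\sum_k\langle G_{q,k},f\rangle^2$ tend to zero uniformly. So does the remaining error term, because
\[
\Big|\sum\langle L_kG_{q,k},f\rangle\Big|\le\|(G_{q,k})\|_*\|(\nabla L_kf)\|_2\lesssim_f\delta_{q+1}\tau_q^{1/2}\lambda_q^{1-\alpha}\lesssim_f\delta_{q+1},
\]
by \eqref{small} below. All other terms converge, the stochastic integral by the It\^o isometry. Hence $u$ is a solution. The claims on the energy and on $u(0)$ follow from \eqref{ind2} and Lemma \ref{step}.

Finally, in case (C) we have $\tau_0\le T$ for large $\lambda_0$, and on $\{\sigma=T\}$,
\[
\sup_t\|u\|_2\ge c\lambda_0\Lambda_0^{-s/2}-C-C\lambda_0\Lambda_0^{-r\beta}.
\]
As $s\le\beta$, the right side tends to infinity with $\lambda_0$. \qed

\subsection{Proof of Lemma \ref{step}}\label{s43}
We drop the index $q$ and write
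\[
\delta=\delta_{q+1},\qquad \delta_+=\delta_{q+2},\qquad R=\cR F_q,\qquad \Gamma_k=\cR G_{q,k}.
\]
On other symbols a plus sign denotes level $q+1$. The weighted norms use $\mu=\mu_q$. Sums in $k$ run over $\nu_k\le\lambda$ until the last step.

We write $A\lessapprox B$ for $A\lesssim\lambda^{c\epsilon}B$, where $c$ is an absolute constant; in particular, $c$ does not depend on $N$. We write $O(B)$ for a field whose supremum is $\lessapprox B$. Since $\Lambda\simeq\lambda^{r-1}$, we can choose $\epsilon$ so that these losses are smaller than each of the finitely many positive powers of $\Lambda$ used to absorb them. Constants are absorbed by taking $\lambda_0$ large.

\smallskip
{\it Step 1: scales.} We have $\lambda_+^{-2\beta}\le\delta\le\lambda^2$ and $\tau\ge\lambda^{-3}$. By definition,
\begin{equation}\label{scales}
\tau^2\delta\lambda^2=\Lambda^{-2/3},\qquad \delta^{1/2}/\lambda_+=\tau\delta\Lambda^{-2/3}.
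\end{equation}
Since $\tau\lesssim\lambda^{r\beta-1}$, the second condition in \eqref{r} gives
\begin{equation}\label{small}
\tau^{1/2}\lambda^{1-\alpha}\lesssim\Lambda^{-5}.
\end{equation}
Note that $\mu^{d/p}\le\lambda^\epsilon$ and $\tau\delta_q^{1/2}\lambda=\Lambda^{\beta-1/3}\le\Lambda^{-2s}$. Bernstein's inequality and \eqref{ind} therefore give, for every $n$,
\begin{equation}\label{input}
\begin{gathered}
\tau\|\nabla u\|_{n,\infty}\lesssim\lambda^{2\epsilon}\Lambda^{-2s},\qquad \|R\|_{n,p}\lesssim\delta\Lambda^{-2s},\\
\|(\Gamma_k)\|_{n,\infty}\lesssim\lambda^\epsilon\delta\tau^{1/2}\Lambda^{-1}.
\end{gathered}
\end{equation}

\smallskip
{\it Step 2: flows and the stopping time.} Extend $u$ and $\Gamma_k$ by zero after $\sigma_q$, and let $t_j=j\tau$. On $[t_j,t_{j+2}]$, let $X_j$ solve \eqref{flow} with $X_j(t_j)=\mathrm{id}$. Let $\Phi_j$ be its inverse, and put
\[
H_j(t)=\sum\int_{t_j}^t\Gamma_k(X_j)\,dW^k .
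\]
Let $\sigma_+$ be the minimum of $\sigma_q$ and the first time at which, for some $j$, one of the bounds
\begin{equation}\label{good}
\|X_j-\mathrm{id}\|_\infty+\|\nabla X_j-I\|_{N,\infty}<\lambda^{3\epsilon}\Lambda^{-2s},\qquad \|H_j\|_{N,p}<\tau\delta\Lambda^{-1/2}
\end{equation}
fails. The left sides are continuous and vanish at $t_j$, so $\sigma_+>0$.

To estimate $\PP(\sigma_+<\sigma_q)$, put $w_0=\lambda^{2\epsilon}\Lambda^{-2s}\le1$. Rescale space by $\mu$ and time by $1/\tau$. In It\^o form, \eqref{flow} then has drift and diffusion coefficients
\[
\tau\mu\Big(u+\frac12\sum\partial_{b_k}b_k\Big)(\cdot/\mu),\qquad -\tau^{1/2}\mu\,b_k(\cdot/\mu).
\]
By \eqref{sums}, \eqref{small} and \eqref{input}, their derivatives of each positive order are $\lesssim w_0$, with the $\ell^2$ norm in $k$. Each derivative of the flow solves a linear equation whose source consists of such derivatives multiplied by lower derivatives of the flow. The Burkholder--Davis--Gundy inequality, Gronwall's lemma and induction on $n$ give, in the original variables and for all $x$, $n$ and $m\ge2$,
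\[
\mathbb E\sup_t|\mu^{-n}\nabla^n(\nabla X_j-I)(t,x)|^m\le C_{n,m}w_0^m .
\]
The same bound holds for $X_j(t,x)-x$, because $\|u\|_\infty\lesssim\|\nabla u\|_\infty$ and $\tau^{1/2}\lesssim w_0$. Applying the Burkholder--Davis--Gundy inequality once more,
\[
\mathbb E\sup_t|\mu^{-n}\nabla^nH_j(t,x)|^m\le C_{n,m}(\lambda^\epsilon\tau\delta\Lambda^{-1})^m .
\]
Integrate in $x$ and use \eqref{sob} with exponent $m$. Markov's inequality shows that \eqref{good} fails for a given $j$ with probability at most $C_m\mu^d\lambda^{-\epsilon m}$. There are at most $T\lambda^3+1$ windows, so a large $m$ gives $\PP(\sigma_+<\sigma_q)\le\lambda^{-1}$.

From now on $t\le\sigma_+$. We also set $X_{-1}=X_0$ and $\Phi_{-1}=\Phi_0$.

\smallskip
{\it Step 3: directions and cutoffs.} Let $\mathcal Z$ consist of the vectors $\mathbf e_i$ and $\mathbf e_i\pm\mathbf e_l$, $i<l$. The matrices $\zeta\otimes\zeta$, $\zeta\in\mathcal Z$, span the symmetric matrices, and their sum is $(2d-1)I$. Fix linear forms $\ell_\zeta$ such that $Z=\sum_\zeta\ell_\zeta(Z)\,\zeta\otimes\zeta$ for every symmetric $Z$. Fix also the following smooth functions.
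\begin{itemize}
\item Functions $g_{i,\zeta}$ on $\mathbb R$, for $i\in\{0,1\}$ and $\zeta\in\mathcal Z$, with disjoint supports and $\int g_{i,\zeta}^2=1$. They are supported in $(0,\frac13)$ if $i=0$, and in $(\frac23,1)$ if $i=1$.
\item A function $\eta$ supported in $(\frac13,\frac53)$ with $\sum_{j\in\mathbb Z}\eta^2(\cdot-j)=1$.
\item Functions $\chi_0,\chi_1,\psi_0,\psi_1$ of $x_1$, indexed modulo two, with $\int\chi_i^2=1$ and $\psi_0^2+\psi_1^2=1$. The support of $\chi_i$ is disjoint from those of $\chi_{i+1}$ and $\psi_i$.
\end{itemize}
Write $\eta_j=\eta(t/\tau-j)$ and define
\[
E=\sum_{j\ge-1}\eta_j^2\big[\chi_j^2\,\nabla X_j\mathbf e_2\otimes\nabla X_j\mathbf e_2\big](\Phi_j),\qquad E_0=\sum_{j\ge-1}\eta_j^2\chi_j^2\,\mathbf e_2\otimes\mathbf e_2 .
\]
This is the stress of a shear wave that will carry the energy. Since $\chi_j$ depends only on $x_1$, and by \eqref{good},
\begin{equation}\label{E}
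\dv E_0=0,\qquad \|E-E_0\|_{N,\infty}\lessapprox\Lambda^{-2s},\qquad \mathsf m:=\int\tr E\in[\tfrac12,2].
\end{equation}

\smallskip
{\it Step 4: the corrector.} We construct a solenoidal It\^o field $z$, one window at a time, so that $Z_j=\cR z(t_j)$ satisfies
\begin{equation}\label{Zj}
\|Z_j\|_{N,p}\le\tau\delta\Lambda^{-3s/2}.
\end{equation}
In case (E) take $z(0)=0$. In case (C) take $z(0)=(\Pi_{\lambda_+^{1/r}}-\Pi_{\lambda^{1/r}})\uin$. Then $\|Z_0\|_{N,p}\lesssim\lambda^{-(1+\gamma')/r}$, while the right side of \eqref{Zj} is $\gtrsim\lambda^{-r(1+\beta)}$. So \eqref{Zj} holds for $j=0$ by \eqref{r}.

Assume \eqref{Zj} for some $j$, and set
\[
\rho=\delta\Lambda^{-s},\qquad a_{j,\zeta}=\big(\rho+\ell_\zeta(Z_j)/\tau\big)^{1/2},\qquad c_{j,i,\zeta}=g_{i,\zeta}(t/\tau-j)\,\psi_{j-1+i}\,a_{j,\zeta}.
\]
By \eqref{sob} we have $a_{j,\zeta}^2\simeq\rho$, $\|a_{j,\zeta}^2\|_{N,p}\lesssim\rho$ and $\|a_{j,\zeta}\|_{N-1,\infty}\lesssim\rho^{1/2}$. The cutoffs were chosen so that
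\begin{equation}\label{cancel}
\int_{t_j}^{t_{j+1}}\sum_{i,\zeta}c_{j,i,\zeta}^2\,\zeta\otimes\zeta\,dt=Z_j+(2d-1)\tau\rho I .
\end{equation}
On $[t_j,t_{j+1}]$ define
\[
B=\sum_{i,\zeta}\big[c_{j,i,\zeta}^2\,\nabla X_j\zeta\otimes\nabla X_j\zeta\big](\Phi_j),
\]
so that $\|B\|_{N,p}+\|B\|_\infty\lesssim\rho$. On the same window let $z=\cP\dv Z$, where
\begin{equation}\label{Z}
\cD Z=-\big(\cK_uZ+R+B+\kappa_0(E-E_0)\big)dt-\sum\Gamma_k\,dW^k,\qquad Z(t_j)=Z_j .
\end{equation}
Here $\kappa_0=0$ in case (C), and in case (E)
\[
\kappa_0(t)=\mathsf m^{-1}\Big(e-\delta_+-\|u\|_2^2-2\langle u,z\rangle-\int\tr B\Big).
\]
Since $\langle u,z\rangle=-\langle\nabla u,Z\rangle$, the function $\kappa_0$ is affine in $Z$. Therefore \eqref{Z} reads
\begin{equation}\label{ode}
Z(t,X_j(t))=Z_j-\int_{t_j}^t(\cK'Z+B+f)(X_j)\,dt'-H_j(t),
\end{equation}
where $\cK'$ is linear. By \eqref{ind2}, \eqref{input} and \eqref{E}, the norm of $\cK'$ for $\|\cdot\|_{N,p}$ is $\lessapprox\tau^{-1}\Lambda^{-2s}$, and $\|f\|_{N,p}\lessapprox\delta\Lambda^{-2s}$.

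For each $\omega$, \eqref{ode} is a linear integral equation for $Z(X_j)$ with bounded coefficients in every $W^{n,p}$. It has a unique smooth adapted solution, and Gronwall's lemma gives $\|Z\|_{N,p}\lesssim\tau\rho$.

Now evaluate \eqref{ode} at $t_{j+1}$. By \eqref{good}, replacing $\nabla X_j$ by $I$ in $B(X_j)$ costs $\lessapprox\rho\Lambda^{-2s}$. Hence \eqref{cancel} yields
\[
\|Z(t_{j+1})+(2d-1)\tau\rho I\|_{N,p}\lessapprox\tau\delta\Lambda^{-2s}.
\]
The operator $\cR\cP\dv$ is bounded and annihilates constants. So $Z_{j+1}=\cR\cP\dv Z(t_{j+1})$ satisfies \eqref{Zj}, and the induction continues. The tensor $Z$ is reset at each $t_j$, but $z$ is continuous in time.

By \eqref{sob} and \eqref{scales},
\begin{equation}\label{z}
\|z\|_{N-2,\infty}\lessapprox\delta^{1/2}\Lambda^{-1/3},\qquad \tau\mu\|z\|_{N-2,\infty}\lessapprox\Lambda^{-2/3}.
\end{equation}
In particular, $\bar u=u+z$ satisfies $\|\nabla\bar u\|_\infty\le1/\tau$. Apply Lemma \ref{lin} to \eqref{Z}, add \eqref{approx}, and use $\dv E_0=0$. The old errors $R$ and $\Gamma_k$ cancel, leaving
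\begin{equation}\label{ubar}
\cS\bar u+\cP\dv(\bar u\otimes\bar u)\,dt=\cP\dv\Big((R^{(1)}-B-\kappa_0E)\,dt-\sum\cC_kZ\,dW^k\Big).
\end{equation}
Here $R^{(1)}=z\otimes z+\mathcal E$. By \eqref{small} and \eqref{z},
\begin{equation}\label{R1}
\|R^{(1)}\|_p\lessapprox\delta\Lambda^{-2/3},\qquad \|(\cC_kZ)\|_{1,p}\lesssim\lambda^{1-\alpha}\tau\rho\lesssim\delta\tau^{1/2}\Lambda^{-5}.
\end{equation}

\smallskip
{\it Step 5: the energy amplitude.} Say that an It\^o field $f$, with $df=f_0\,dt+\sum f_k\,dW^k$, has \emph{size} $A$ if
\[
\|f\|_\infty+\tau\|f_0\|_\infty+\tau^{1/2}\Lambda^5\|(f_k)\|_\infty\lesssim A .
\]
By It\^o's formula, sizes multiply under products. They are preserved by integration in $x$. If $f$ has size $A$ and $f\gtrsim A$, then $1/f$ and $\sqrt f$ have sizes $1/A$ and $\sqrt A$.

Differentiating \eqref{flow} and using \eqref{small} and \eqref{input}, we see that $\nabla X_j$ has size $1$. Since $X_j$ preserves volume, $\mathsf m$ has size $1$ and $\int\tr B$ has size $\rho$.

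In case (C) put $\kappa=0$. In case (E) put
\begin{equation}\label{kappa}
\kappa=\mathsf m^{-1}\Big(e-\delta_+-\|\bar u\|_2^2-\int\tr B\Big)=\kappa_0-\mathsf m^{-1}\|z\|_2^2 .
\end{equation}
The quantities $\delta_+$, $\rho$, $\|z\|_2^2$ and $|\langle u,z\rangle|\lesssim\|\nabla u\|_2\,\tau\rho$ are all $o(\delta)$. So \eqref{ind2} gives $\kappa\simeq\kappa_0\simeq\delta$.

Apply \eqref{ito} to \eqref{ubar}. By \eqref{scales} and \eqref{R1}, the drift of $\|\bar u\|_2^2$ is
\[
\lesssim\delta/\tau+\mu^2\delta^2\tau\Lambda^{-10}\lesssim\delta/\tau,
\]
and its diffusion coefficients have $\ell^2$ norm $\lesssim\delta\tau^{-1/2}\Lambda^{-5}$. Also $|e'|\le M\lesssim\delta/\tau$, because $3r\beta<1$. Thus $\kappa$ has size $\delta$, and $\sqrt\kappa$ has size $\delta^{1/2}$.

\smallskip
{\it Step 6: the waves.} A wave is specified by an index $j$, an amplitude $c$, and orthogonal nonzero integer vectors $\zeta,\xi$. There are two families.
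\begin{itemize}
\item For $j\ge0$, $i\in\{0,1\}$ and $\zeta\in\mathcal Z$, take $c=c_{j,i,\zeta}$ and a fixed $\xi\perp\zeta$.
\item In case (E), for $j\ge-1$, take $c=\sqrt\kappa\,\eta_j\chi_j$, $\zeta=\mathbf e_2$ and $\xi=\mathbf e_1$.
\end{itemize}
In both families $c$ has size $\delta^{1/2}$ and $\|c\|_{N-1,\infty}\lesssim\delta^{1/2}$.

At each time at most two amplitudes are nonzero, and their supports are a fixed distance apart. Indeed, the first third of window $j$ involves only $\psi_{j-1}$ and $\chi_{j-1}$, the middle third only $\chi_{j-1}$ and $\chi_j$, and the last third only $\psi_j$ and $\chi_j$. By \eqref{good}, the functions $c(\Phi_j)$ of different waves have disjoint supports.

For each wave let $\hat z=(\nabla X_j)^{-1}z(X_j)$, and solve
\[
\partial_t\hat\varphi+\hat z\cdot\nabla\hat\varphi=0,\qquad \hat\varphi(\max\{t_j,0\},x)=\xi\cdot x .
\]
By \eqref{z}, $\tau\|\nabla\hat z\|_{N-3,\infty}\lessapprox\Lambda^{-2/3}$. Differentiating and integrating along characteristics gives $\|\nabla\hat\varphi-\xi\|_{N-3,\infty}\lessapprox\Lambda^{-2/3}$. Set
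\[
\varphi=\hat\varphi(\Phi_j),\qquad V=[c\,\nabla X_j\zeta](\Phi_j),\qquad V'=|\xi|^{-2}[\nabla X_j\xi](\Phi_j).
\]
The chain rule gives
\begin{equation}\label{orth}
V\cdot\nabla\varphi=O(\delta^{1/2}\Lambda^{-2/3}),\qquad V'\cdot\nabla\varphi=1+O(\Lambda^{-2/3}).
\end{equation}
Moreover $\sum V\otimes V=B+\kappa E$, the sum being over all waves. Define
\[
Y=\frac{\sqrt2}{\lambda_+}\sum_{\rm waves}\sin(\lambda_+\varphi)\,(V\otimes V'-V'\otimes V),\qquad w=\dv Y .
\]
The field $Y$ is periodic because $\lambda_+\xi\in\mathbb Z^d$. It is antisymmetric, so $w=\cP\dv Y$. By \eqref{scales} and \eqref{orth},
\begin{equation}\label{w}
\begin{gathered}
w=\sqrt2\sum\cos(\lambda_+\varphi)V+O(\delta^{1/2}\Lambda^{-2/3}),\\
\|Y\|_\infty\lesssim\tau\delta\Lambda^{-2/3},\qquad \|\nabla^nw\|_\infty\lesssim\delta^{1/2}\lambda_+^n\quad(n\le N-3).
\end{gathered}
\end{equation}

\smallskip
{\it Step 7: the new errors.} Each summand of $Y$, composed with $X_j$, has the form $\lambda_+^{-1}\sin(\lambda_+\hat\varphi)A$. Here $A$ has size $\delta^{1/2}$ and $\|\nabla A\|_\infty\lesssim\mu\delta^{1/2}$. Composition with $X_j$ turns $\cD+\partial_z\,dt$ into $d+\partial_{\hat z}\,dt$, which annihilates $\hat\varphi$. Hence, by \eqref{scales} and \eqref{z},
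\begin{gather*}
\cD Y=(A_0-\partial_zY)\,dt+\sum A_k\,dW^k,\\
\|A_0\|_\infty\lesssim\delta\Lambda^{-2/3},\qquad \|(A_k)\|_\infty\lesssim\delta\tau^{1/2}\Lambda^{-5}.
\end{gather*}
Apply Lemma \ref{lin} to $Y$, and Lemma \ref{key}(b) with $h=z$. The terms $\partial_zY$ cancel, and we obtain
\begin{equation}\label{wlin}
\cS w+\cP\dv(\bar u\otimes w+w\otimes\bar u)\,dt=\cP\dv\Big(R^{(2)}dt+\sum(A_k-\cC_kY)\,dW^k\Big).
\end{equation}
Here $R^{(2)}=A_0+(\cK_u+\cK_z)Y+\mathcal E$ satisfies $\|R^{(2)}\|_p\lesssim\delta\Lambda^{-2/3}$.

For the quadratic term, let
\[
\Xi_{ilm}=\sum_{\rm waves}\frac{\sin(2\lambda_+\varphi)}{2\lambda_+}\,V_i(V_lV'_m-V'_lV_m).
\]
By \eqref{orth}, $\partial_m\Xi_{ilm}=\sum\cos(2\lambda_+\varphi)V_iV_l+O(\delta\Lambda^{-2/3})$. Since the waves have disjoint supports, \eqref{w} gives
\begin{equation}\label{ww}
w_iw_l=(B+\kappa E)_{il}+\partial_m\Xi_{ilm}+R^{(3)}_{il},\qquad R^{(3)}=O(\delta\Lambda^{-2/3}).
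\end{equation}
The matrix $\partial_m\Xi_{ilm}$ has zero mean. It also has zero divergence, because $\Xi$ is antisymmetric in $l$ and $m$.

Let $u'=\bar u+w$. Adding \eqref{ubar}, \eqref{wlin} and $\cP\dv$ of \eqref{ww}, we find that $u'$ satisfies \eqref{approx} with errors $F'=\cP\dv R'$ and $G'_k=\cP\dv\Gamma'_k$, where
\[
R'=R^{(1)}+R^{(2)}+R^{(3)}+(\kappa-\kappa_0)E,\qquad \Gamma'_k=A_k-\cC_k(Y+Z).
\]
Therefore
\begin{equation}\label{new}
\|R'\|_p\lessapprox\delta\Lambda^{-2/3},\qquad \|(\Gamma'_k)\|_p\lesssim\delta\tau^{1/2}\Lambda^{-5}.
\end{equation}
We also have $|\langle\bar u,w\rangle|\le\|\nabla\bar u\|_2\|Y\|_2\lesssim\delta\Lambda^{-2/3}$. So in case (E), \eqref{kappa} and \eqref{ww} give
\begin{equation}\label{en}
\|u'\|_2^2=e-\delta_++O(\delta\Lambda^{-2/3}).
\end{equation}

\smallskip
{\it Step 8: frequency truncation and the next noise modes.} Let $\Pi=\Pi_{\mu_+}$ and $u_+=\Pi u'=u+\Pi(z+w)$. By \eqref{ind}, \eqref{z} and \eqref{w},
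\[
\|u_+-u\|_p\lesssim\delta^{1/2},\qquad \|\nabla^nu'\|_p\lesssim\delta^{1/2}\lambda_+^n\quad(1\le n\le N-3).
\]
This gives the first bound of \eqref{ind} at level $q+1$. It also shows that $u^\sharp=(1-\Pi_{\mu_+/4})u'$ satisfies
\[
\|u^\sharp\|_{C^1}\lesssim\delta^{1/2}\mu_+^2\lambda_+^{-\epsilon(N-3)}\le\lambda^{-100},
\]
once $N$ is large. This fixes $N$.

With the cutoff still equal to $\lambda$, the errors of $u_+$ are $\Pi G'_k+[\Pi,L_k]u'$ and
\begin{multline*}
\Pi F'+\cP\dv\big(u_+\otimes u_+-\Pi(u'\otimes u')\big)\\
+\sum\Big(\tfrac12[\Pi,L_k^2]u'-L_k[\Pi,L_k]u'+[\Pi,L_k]G'_k\Big).
\end{multline*}
The terms that contain $u'$ explicitly vanish when $u'$ is replaced by $u'-u^\sharp$, whose degree is at most $\mu_+/4$. Their total contribution in $\|\cdot\|_*$ is therefore at most $\lambda^{-90}$.

For the last term, $[\Pi,L_k]G'_k=\cP\dv[\Pi,\partial_{b_k}+\cC_k]\Gamma'_k$. If $k_0$ is the convolution kernel of $\Pi$, then $[\partial_{b_k},\Pi]$ has kernel
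\begin{equation}\label{DL}
\nabla k_0(x-y)\cdot(b_k(x)-b_k(y)),
\end{equation}
and hence norm $\lesssim\theta_k\nu_k$ on $L^p$, as in \cite{DL}. So the last term contributes $\lesssim\lambda^{1-\alpha}\|(\Gamma'_k)\|_p\lesssim\delta\Lambda^{-10}$.

Now raise the cutoff to $\lambda_+$. The field $u_+$ is not driven by the modes with $\lambda<\nu_k\le\lambda_+$. By \eqref{S}, each of them creates the error $G_k=-L_ku_+$ and adds $\frac12L_k^2u_+$ to $F$. We have
\[
L_ku_+=\cP\dv(\nabla u_+\,\mathcal Ab_k),\qquad L_k^2u_+=\cP\dv(L_ku_+\otimes b_k).
\]
Also $\|\nabla u_+\|_p\lesssim\delta^{1/2}\lambda_+=\lambda^2\tau\delta\Lambda^{4/3}$. Summing over the new modes with \eqref{sums} and \eqref{small},
\begin{align*}
\|(L_ku_+)\|_*&\lesssim\lambda^{1-\alpha}\tau\delta\Lambda^{4/3}\lesssim\delta\tau^{1/2}\Lambda^{-3},\\
\sum\|L_k^2u_+\|_*&\lesssim\lambda^{2-2\alpha}\tau\delta\Lambda^{4/3}\lesssim\delta\Lambda^{-8}.
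\end{align*}
Together with \eqref{new}, this gives
\[
\|F_+\|_*\lessapprox\delta\Lambda^{-2/3},\qquad \|(G_{+,k})\|_*\lesssim\delta\tau^{1/2}\Lambda^{-3}.
\]
The bounds required at level $q+1$ are
\[
\delta_+\Lambda_+^{-2s}\simeq\delta\Lambda^{-2r(\beta+s)},\qquad \delta_+\tau_+^{1/2}\Lambda_+^{-1}\simeq\delta\tau^{1/2}\Lambda^{-\frac32r\beta-\frac12-\frac{r-1}6-r}.
\]
By \eqref{r}, the first exponent of $\Lambda$ exceeds $-2/3$ and the second exceeds $-3$. This proves \eqref{ind}.

In case (E), \eqref{en} and the bound on $u^\sharp$ give $e-\|u_+\|_2^2\in[\delta_+/2,2\delta_+]$, which implies \eqref{ind2}. At $t=0$ we have $z=0$, $B=0$ and $X_0=\mathrm{id}$, so $u_+(0)$ is determined by $u(0)$ and $e(0)$.

In case (C), $w(0)=0$, so \eqref{ind2} follows from the choice of $z(0)$. At a time in $(0,\tau)$ at which some $g_{i,\zeta}^2(t/\tau)\ge1$, \eqref{ww} gives $\|w\|_2^2\gtrsim\rho$, while $\|z\|_2^2+\|u^\sharp\|_2^2=o(\rho)$. Hence $\|u_+-u\|_2\gtrsim\rho^{1/2}$ at that time. \qed

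\section{Global existence and non-uniqueness}\label{s5}
\begin{proof}[Proof of Theorem \ref{main}{\rm(i)} and {\rm(ii)}]
Let $(\mathcal F_t)$ be the augmented filtration of $(W^k)$. Choose exponents $\gamma_*>\gamma_1>\gamma_2>\dots>\gamma$, with $\gamma_1<\gamma'$ in part (ii). Theorem \ref{local} with exponent $\gamma_1$ gives a solution on an interval $[0,\sigma^1]$. We use case (E) for (i), and case (C) with $T=1$ for (ii).

Suppose that $u$ has been defined on $[0,\sigma^n]$ and is bounded in $C^{\gamma_n}$ by a deterministic constant. Apply case (C) to the datum $u(\sigma^n)$, the filtration $(\mathcal F_{\sigma^n+t})$ and the Brownian motions $W^k_{\sigma^n+t}-W^k_{\sigma^n}$. Take the exponents $\gamma_{n+1}<\gamma_n$, the time $T=1$, and a constant $M\ge2^n$ that bounds the datum. Concatenation extends $u$ as an adapted solution up to a stopping time $\sigma^{n+1}$. The extension is bounded in $C^{\gamma_{n+1}}$ by a deterministic constant, and
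\[
\PP(\sigma^{n+1}\ne\sigma^n+1)\le2^{-n}.
\]
By the Borel--Cantelli lemma, $\sigma^n\to\infty$ almost surely. We obtain a solution in $C([0,\infty);C^\gamma)$.

This proves (i), with $\sigma=\sigma^1$ and $\uin=u(0)$. In (ii), for every $K$ we have constructed a solution with $\PP(\sup_{t\le1}\|u(t)\|_2\ge K)\ge2/3$. No finite family of laws on $C([0,1];L^2)$ has this property for all $K$.
\end{proof}

\section{Energy conservation}\label{s6}
We combine the estimate of \cite{CET} with a double commutator argument of the kind used for stochastic transport in \cite{PS}.

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
We may assume $\gamma<1$. Let $J_\ell$ be a standard even mollifier at scale $\ell$, and let $J=J_\ell^2$. The process $J_\ell u$ is an $L^2$-valued It\^o process, and the antisymmetry of $L_k$ gives
\begin{multline}\label{bal}
d\|J_\ell u\|_2^2=2\langle u\otimes u,\nabla Ju\rangle\,dt\\
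+\frac12\sum_k\langle[L_k,[L_k,J]]u,u\rangle\,dt-\sum_k\langle[L_k,J]u,u\rangle\,dW^k .
\end{multline}
By \cite{CET}, $|\langle u\otimes u,\nabla Ju\rangle|\lesssim\ell^{3\gamma-1}\|u\|_{C^\gamma}^3$, so the time integral of the first term tends to zero.

Let $k_0$ now denote the kernel of $J$. The operator $[\partial_{b_k},J]$ has kernel \eqref{DL}. The kernel of $[\partial_{b_k},[\partial_{b_k},J]]$ is
\[
\nabla^2k_0(x-y):(b_k(x)-b_k(y))^{\otimes2}+\nabla k_0(x-y)\cdot\big(\partial_{b_k}b_k(x)-\partial_{b_k}b_k(y)\big).
\]
Their norms on $L^2$ are thus $\lesssim\theta_k\nu_k$ and $\lesssim\theta_k^2\nu_k^2$, uniformly in $\ell$. By Lemma \ref{key}(a), $L_k=\partial_{b_k}-\mathcal Q_{b_k}$ on solenoidal fields. Lemma \ref{key}(c) and the Jacobi identity show that the same two bounds hold for $[L_k,J]$ and $[L_k,[L_k,J]]$.

On the other hand, antisymmetry and $\|L_kf\|_2\le\theta_k\|\nabla f\|_2$ give
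\[
\|[L_k,J]f\|_2\lesssim\theta_k\|f\|_{H^1},\qquad |\langle[L_k,[L_k,J]]f,g\rangle|\lesssim\theta_k^2\|f\|_{H^1}\|g\|_{H^1}.
\]
Interpolating between the two sets of bounds,
\[
\|[L_k,J]u\|_2^2+|\langle[L_k,[L_k,J]]u,u\rangle|\lesssim\theta_k^2\nu_k^{2\alpha}\|u\|_{H^{1-\alpha}}^2 .
\]
The right side is summable in $k$ and integrable in time, because $C^\gamma\subset H^{1-\alpha}$. For fixed $k$ and $t$, the left side tends to zero as $\ell\to0$. This is clear for smooth fields, and follows in general from the uniform $L^2$ bounds.

By dominated convergence, the integral of the second term in \eqref{bal} and the quadratic variation of the third tend to zero almost surely. Letting $\ell\to0$ gives $\|u(t)\|_2=\|u(0)\|_2$ almost surely for each $t\le T$, and then for all such $t$ by continuity.
\end{proof}

\end{document}
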